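\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathrm{PP}}
\newcommand{\Row}{\mathrm{Row}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title{Cyclic sieving for rowmotion and minuscule representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two conjectures of Hopkins: piecewise-linear rowmotion on plane partitions of arbitrary height exhibits cyclic sieving for every minuscule poset and for every root poset of coincidental type. The proof solves the underlying tropical recurrence by highest monomials in the coordinate ring of a minuscule variety, in a basis obtained from a Frobenius splitting.
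\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Piecewise-linear rowmotion was defined by Einstein and Propp \cite{EP}. It permutes the plane partitions of height $m$ on a finite poset. For a graded poset it is conjugate to the time evolution of the recurrence
\begin{equation}\label{rec}
\lambda_{s+1}(x)+\lambda_{s-1}(x)=\min_{y\lessdot x}\lambda_s(y)+\max_{x\lessdot y}\lambda_s(y),
\end{equation}
where the rank of $x$ has the parity of $s+1$. For a rectangle this is a tropical form of the $T$-system of type $A\times A$, and its periodicity \cite{GR} is a form of Zamolodchikov periodicity. Periodicity holds for all minuscule posets \cite{GPT,Ok}.

Hopkins \cite{Ho1,Ho2,Ho3} conjectured a description of the whole orbit structure, as a cyclic sieving phenomenon in the sense of \cite{RSW}: the number of fixed points of each power of rowmotion should be the value of an explicit product at a root of unity. One conjecture concerns the minuscule posets. The other concerns the root posets of the coincidental types $A_n$, $B_n$, $H_3$, $I_2(h)$.

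For $m=1$ these statements are theorems of Rush--Shi \cite{RS}, Armstrong--Stump--Thomas \cite{AST} and Cuntz--Stump \cite{CS}. For arbitrary $m$, the case of the rectangle is equivalent to a theorem of Rhoades \cite{Rh}, reproved by Shen and Weng \cite{ShW} with theta functions, and type $B_n$ reduces to it by work of Johnson and Liu \cite{JL}. In type $A_n$, cyclic sieving with a different polynomial is proved in \cite{PPSS}, and height two is treated in \cite{HKP}. To our knowledge the conjectures remained open for the shifted staircases, for $E_6$ and $E_7$, and for the root posets of types $A_n$ and $H_3$.

In this note we prove both conjectures. The proof for minuscule posets is uniform. The general idea of solving the recurrence by representation theory is suggested by Hernandez's proof \cite{He} of the periodicity of quantum $T$-systems of type $A_n\times A_\ell$. There, a solution is written in a ring supplied by representation theory, where the period is apparent. Coefficients $\F_r$ circulate around the boundary, and highest monomials force the normalizations. At the classical level that ring is a quotient of the coordinate ring of a Grassmannian \cite{HL}, and the boundary values are the Pl\"ucker coordinates in one orbit of a Coxeter element. We use instead the coordinate ring of any minuscule variety, or a quotient of it, with an automorphism $\kappa$ of finite order. The orbit of the highest weight vector plays the role of the coefficients. We obtain every plane partition solution of \eqref{rec} as the sequence of highest monomials of one element of the ring. Fixed points are then counted by traces of powers of $\kappa$.

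The main point is to construct these elements. The product of the coefficients defines a Frobenius splitting, in the spirit of \cite{MR,Kn}, and the splitting yields a basis compatible with many notions of highest monomial at once. This kind of property is called valuative independence; see \cite{CMMM} for theta functions and \cite{BL} for Calabi--Yau pairs. We give a direct proof of the case we need. Bijections attached to pairs of valuations are studied in \cite{BG}, and Coxeter orbits of Pl\"ucker coordinates serve as frozen variables in \cite{DD}.

Section \ref{statement} contains the statements and examples. Section \ref{un} collects what we need on minuscule representations. In Section \ref{deux} we construct the basis, solve the recurrence and derive a trace formula. The two conjectures are deduced in Section \ref{trois}.

\section{Rowmotion and cyclic sieving}\label{statement}

We write $\ee(a)=\exp(2\pi\sqrt{-1}\,a)$.

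\subsection{Minuscule posets}

Let $H$ be a finite poset whose maximal chains all have $h-1\geq 1$ elements, with rank function $r:H\to\{1,\dots,h-1\}$. Let $\PP^m(H)$ be the set of order-reversing maps $\lambda:H\to\{0,\dots,m\}$, and put $|\lambda|=\sum_x\lambda(x)$. We identify an order ideal with its indicator function, an element of $\PP^1(H)$. Set
$$a_x(\lambda)=\min_{y\lessdot x}\lambda(y)-\lambda(x),\qquad b_x(\lambda)=\lambda(x)-\max_{x\lessdot y}\lambda(y),$$
where an empty minimum is $m$ and an empty maximum is $0$. For an order ideal, $a_x=1$ means that $x$ can be added and $b_x=1$ that $x$ can be removed.

The toggle at $x$ replaces $\lambda(x)$ by $\lambda(x)+a_x(\lambda)-b_x(\lambda)$. It exchanges $a_x$ and $b_x$. Rowmotion $\Row$ is the product of all toggles, from the top rank to the bottom rank. We study
$$\Fix(H,m,k)=\#\{\lambda\in\PP^m(H)\mid \Row^k\lambda=\lambda\}\qquad(m,k\geq 0).$$

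Let $\tau_s$ be the product of the toggles at all $x$ with $r(x)\equiv s \pmod 2$. Then $\gamma=\tau_2\tau_1$ is conjugate to $\Row$ \cite{StW,EP}, so $\Fix(H,m,k)$ also counts the fixed points of $\gamma^k$. It does not change when $H$ is replaced by its dual. The \emph{trajectory} of $\lambda$ is given by $\lambda_0=\lambda$ and $\lambda_s=\tau_s\lambda_{s-1}$. It satisfies \eqref{rec}.

The minuscule posets are the rectangles (type $A$), the shifted staircases and double-tailed diamonds (type $D$), and two posets with $16$ and $27$ elements (types $E_6$, $E_7$). For such a poset $P$, the number $h$ is the Coxeter number, and by \cite{P1}
$$M(P,m;q):=\sum_{\lambda\in\PP^m(P)}q^{|\lambda|}=\prod_{x\in P}\frac{1-q^{m+r(x)}}{1-q^{r(x)}}.$$

\begin{thm}\label{main1}
For every minuscule poset $P$ and all $m,k\geq0$,
$$\Fix(P,m,k)=M(P,m;\ee(k/h)).$$
\end{thm}

\begin{ex}
Take type $E_7$ and $m=2$. For $k=1,2,3,6,9,18$ the theorem gives $0,2,3,5,21,1463$ fixed points. So there is one orbit of size $2$, one of size $3$, two of size $9$ and eighty of size $18$.
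\end{ex}

\subsection{Root posets}

Let $W$ be of type $A_n$, $B_n$, $H_3$ or $I_2(h)$, with Coxeter number $h$ and degrees $d_i$. Let $\Phi^+(W)$ be its root poset, which has $h-1$ ranks. For $H_3$ and $I_2(h)$ it was defined by Armstrong \cite{Ar} and is recalled in Section \ref{trois}. Set
$$\Cat(W,m;q)=\prod_{j=0}^{m-1}\prod_i\frac{1-q^{h+d_i+2j}}{1-q^{d_i+2j}}.$$

\begin{thm}\label{main2}
For every such $W$ and all $m,k\geq0$,
$$\Fix(\Phi^+(W),m,k)=\Cat(W,m;\ee(k/2h)).$$
\end{thm}

\begin{rem}\label{cat}
Let $P'$ be the shifted staircase of type $D_6$, whose ranks have sizes $1,1,2,2,3,2,2,1,1$. Comparing the quotients of consecutive terms in $m$, one finds
\begin{gather*}
\Cat(A_n,m;q)=\prod_{1\leq i\leq j\leq n}\frac{1-q^{2m+i+j}}{1-q^{i+j}},\\
\Cat(B_n,m;q)=M([n]\times[n],m;q^2),\qquad \Cat(H_3,m;q)=M(P',m;q^2).
\end{gather*}
Hence the two theorems imply that rowmotion has the same orbit sizes on $\PP^m(\Phi^+(H_3))$ and on $\PP^m(P')$, as predicted in \cite{Ho1}.
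\end{rem}

\begin{ex}\label{exa}
For $A_2$ and $m=1$ the polynomial is $1+q^2+q^3+q^4+q^6$, and the orbits have sizes $2$ and $3$. For $A_3$ and $m=3$, the values at $k=1,2,4,8$ are $0,6,50,330$. So there are $3$ orbits of size $2$, $11$ of size $4$ and $35$ of size $8$.
\end{ex}

\section{Minuscule representations}\label{un}

Let $G$ be a simple, simply connected group of simply-laced type over $\kk=\overline{\mathbb{F}}_p$. Every minuscule poset arises from such a type. The prime $p$ is taken large, in terms of the type only.

Fix an embedding of groups $\kk^*\subset\CC^*$. For an operator of finite order prime to $p$, we write $\tr$ for its Brauer trace, the sum in $\CC$ of its eigenvalues. It is unchanged on passing to the associated graded of a stable filtration. For the reduction of an integer matrix of finite order prime to $p$, it is the usual trace.

\subsection{Colours and toggles}

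See \cite{P1,Gr} for the following facts. Normalize the simple roots by $(\alpha_i,\alpha_i)=2$. Let $V$ be the module with minuscule highest weight $\omega=\sum_i\omega^i\alpha_i$, and $P$ its poset. Each $x\in P$ has a colour $i(x)$, a node of the Dynkin diagram. The elements of a given colour form a chain. The parity of $r(x)$ depends only on $i(x)$, and this defines the bipartition of the diagram into odd and even nodes. The weights of $V$ are the
$$\mu_I=\omega-\sum_{x\in I}\alpha_{i(x)}$$
for $I$ an order ideal of $P$. They form one Weyl group orbit, and
\begin{equation}\label{pair}
(\mu_I,\alpha_i)=\sum_{i(x)=i}\bigl(a_x(I)-b_x(I)\bigr).
\end{equation}

There is a weight basis $(v_I)$ in which the Chevalley generator $F_i$ adds, and $E_i$ removes, an element of colour $i$; the result is zero when this is impossible. Put $x_i(t)=\exp(tE_i)$ and $\dot s_i=\exp(-E_i)\exp(F_i)\exp(-E_i)$. Let $B=TU$ be the Borel subgroup containing the $x_i(t)$. Let $n_s$ be the product of the commuting elements $\dot s_i$ with $i$ of the parity of $s$. Then, with toggles taken in $P$,
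\begin{equation}\label{act}
n_sv_I=(-1)^{|I\setminus\tau_sI|}\,v_{\tau_sI},\qquad uv_I\in v_I+\sum_{J\subsetneq I}\kk v_J\quad(u\in U).
\end{equation}

\subsection{Highest monomials}\label{frames}

Let $H$ be as in Section \ref{statement}. Number its elements by weakly increasing rank, and order the maps $H\to\ZZ$ lexicographically: the first element at which two maps differ decides.

Each $\lambda\in\PP^d(H)$ is uniquely a sum $I_1+\dots+I_d$ of order ideals $I_1\supseteq\dots\supseteq I_d$. The functions $a_x$ and $b_x$ are additive along this chain. Hence
\begin{equation}\label{add}
\tau_s\lambda=\tau_sI_1+\dots+\tau_sI_d,
\end{equation}
although the $\tau_sI_j$ need not form a chain.

Let $A$ be a commutative graded $\kk$-algebra, with elements $v_I\in A_1$ indexed by the order ideals of $H$. Put $v_\lambda=v_{I_1}\cdots v_{I_d}$. We call $(v_I)$ a \emph{frame of shape $H$} if
\begin{itemize}
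\item[(F1)] for each $d\geq0$, the $v_\lambda$ with $\lambda\in\PP^d(H)$ form a basis of $A_d$;
\item[(F2)] $v_Iv_J-v_{I\cap J}v_{I\cup J}$ is a combination of the $v_\lambda$ with $\lambda<I+J$.
\end{itemize}
For arbitrary order ideals $J_1,\dots,J_d$ with sum $\lambda$, we then have
\begin{equation}\label{straight}
v_{J_1}\cdots v_{J_d}\in v_\lambda+\sum_{\lambda'<\lambda}\kk v_{\lambda'}.
\end{equation}
Indeed, finitely many moves $(I,J)\mapsto(I\cap J,I\cup J)$ turn the $J_j$ into a chain. The error terms are products with a smaller sum, so induction on $\lambda$ applies.

For $0\neq f\in A_d$, let $\nu(f)$ be the largest $\lambda$ such that $v_\lambda$ occurs in $f$. We call it the \emph{highest exponent} of $f$, and the corresponding term the \emph{highest term}. By \eqref{straight}, highest exponents add and highest coefficients multiply.

\subsection{The coordinate ring}

Let $R$ be the homogeneous coordinate ring of the closed $G$-orbit in $\mathbb{P}(V^*)$, so that $R_1=V$. By Seshadri's theorem \cite{Se}, $R_d$ is the dual Weyl module of highest weight $d\omega$, and the $v_\lambda$ with $\lambda\in\PP^d(P)$ form a basis of it.

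\begin{lem}
The basis $(v_I)$ of $V$ is a frame of $R$ of shape $P$.
\end{lem}

\begin{proof}
Only (F2) is in question. Let $1,\dots,N$ be the elements of $P$ in order. Evaluation at a family of points of the cone over the orbit gives a ring morphism
$$R\to\kk[t_1,\dots,t_N],\qquad v_I\mapsto\langle v_\emptyset^*,\,x_{i(1)}(t_1)\cdots x_{i(N)}(t_N)v_I\rangle.$$
The image of $v_I$ is a sum of distinct squarefree monomials $t^D$, including $t^I$. Each $D$ has as many elements of each colour as $I$, and $I$ consists of the first elements of each colour. So $t^I$ is the lexicographically largest of them, and the image of $v_\lambda$ has leading term $t^\lambda$. The leading terms of $v_Iv_J$ and $v_{I\cap J}v_{I\cup J}$ cancel, which gives (F2).
\end{proof}

\section{Rowmotion in the coordinate ring}\label{deux}

\subsection{A common basis}

Put $H_k=\{x\in H\mid r(x)\leq k\}$ and
$$\eta=H_0+H_1+\dots+H_{h-1}\in\PP^h(H),\qquad\text{so that }\eta(x)=h-r(x).$$

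\begin{thm}\label{basis}
Let $A$ have $N$ frames of shape $H$, with highest exponents $\nu_1,\dots,\nu_N$. Suppose that some $\delta\in A_h$ satisfies $\nu_j(\delta)=\eta$ for all $j$. Then each $A_m$ has a basis on which every $\nu_j$ is injective.
\end{thm}

\begin{proof}
Fix $m$ and an integer $L>\max(m,h)$. With the elements of $H$ numbered $1,\dots,|H|$, put $\|\lambda\|=\sum_x\lambda(x)L^{|H|-x}$. This function is additive, and it is strictly increasing on $\PP^d(H)$ for $d<L$.

\smallskip
\emph{Step 1: a Rees algebra.} Consider one of the frames. For $f\in A_d$, let $\|f\|$ be the maximum of $\|\lambda\|$ over the $v_\lambda$ occurring in $f$, with $\|0\|=-\infty$. As $L>2$, the proof of \eqref{straight} shows that its error terms satisfy $\|\lambda'\|<\|\lambda\|$, in every degree. So $\|\cdot\|$ defines a multiplicative filtration. Its associated graded is the algebra $\kk[S]$ of the semigroup
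$$S=\{(d,\lambda)\mid\lambda\in\PP^d(H)\}.$$
By Hibi's theorem \cite{Hi}, $\kk[S]$ is Gorenstein, and its canonical module is generated by the monomial of exponent $\hat\eta=(h,\eta)$.

Let $\tilde A\subset A[z]$ be spanned by the $fz^n$ with $f$ homogeneous and $\|f\|\leq n$. This algebra is finitely generated and bigraded, with $\tilde A/z\tilde A=\kk[S]$ and $\tilde A/(z-1)\tilde A=A$. Hence $\tilde A$ and $A$ are Gorenstein. As $A$ and $\kk[S]$ have the same Hilbert series, the canonical module of $A$ is $A(-h)$. (See \cite[Chapters 3 and 4]{BH} for the commutative algebra used in this proof.)

Call an additive map $\psi$ \emph{$p^{-1}$-linear} if $\psi(f^pg)=f\psi(g)$. Duality for the finite Frobenius morphism $\Fr$ gives
$$\mathrm{Hom}_A(\Fr_*A,A(-h))\cong\Fr_*(A(-h)).$$
So there is a $p^{-1}$-linear map $\Psi:A\to A$, sending degree $d$ to degree $(d-(p-1)h)/p$, such that every $p^{-1}$-linear map is $\Psi(g\,\cdot)$ for a unique $g\in A$. Up to a scalar, $\Psi$ is the only one with this effect on degrees. In particular it does not depend on the frame.

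\smallskip
\emph{Step 2: a splitting compatible with all frames.} Define a $p^{-1}$-linear map $\psi_0$ on $\kk[S]$ by sending the monomial of exponent $\sigma$ to that of exponent $(\sigma-(p-1)\hat\eta)/p$ if this vector is integral, and to $0$ otherwise. To see that this makes sense, note that $S$ is defined by the nonnegativity of the integral forms $\lambda(x)-\lambda(y)$ for $x\lessdot y$, $d-\lambda(x)$ for $x$ minimal, and $\lambda(x)$ for $x$ maximal. Each takes the value $1$ at $\hat\eta$. So its value at the new exponent is an integer greater than $-1$.

The $\tilde A$-module $\Fr_*\tilde A$ is maximal Cohen--Macaulay and $\tilde A$ is Gorenstein, so $\mathrm{Ext}^1_{\tilde A}(\Fr_*\tilde A,\tilde A)=0$. Therefore the map $\Fr_*\tilde A\to\tilde A/z\tilde A$ given by $\psi_0$ lifts to a $p^{-1}$-linear map $\tilde\psi:\tilde A\to\tilde A$, which we may take bihomogeneous. By construction $\tilde\psi(z\tilde A)\subset z\tilde A$.

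Put $n_0=(p-1)\|\eta\|$. By homogeneity and $p^{-1}$-linearity, there is a $p^{-1}$-linear map $\psi:A\to A$ with
$$\tilde\psi(fz^{n_0+pk})=\psi(f)z^k\qquad\text{whenever }\|f\|\leq n_0+pk.$$
Thus $\|f\|\leq n_0+pk$ implies $\|\psi(f)\|\leq k$, and $\|f\|<n_0+pk$ implies $\|\psi(f)\|<k$. In other words
$$\|\psi(f)\|\leq(\|f\|-n_0)/p.$$
As $L>h$, the element $\delta^{p-1}z^{n_0}$ lies in $\tilde A$ and reduces modulo $z$ to a nonzero multiple of the monomial of exponent $(p-1)\hat\eta$. So $\psi(\delta^{p-1})$ is a nonzero scalar. By Step 1, $\psi$ is a nonzero multiple of $\Psi$.

The map $\varphi(f)=\Psi(\delta^{p-1}f)/\Psi(\delta^{p-1})$ is therefore the same for all frames. It sends $A_{pm}$ to $A_m$, and
\begin{equation}\label{split}
\varphi(f^p)=f,\qquad\|\varphi(f)\|_j\leq\|f\|_j/p\quad(1\leq j\leq N),
\end{equation}
where $\|\cdot\|_j$ refers to the $j$-th frame.

\smallskip
\emph{Step 3: freeness.} For $\mathbf n\in\ZZ^N$, let $A_d(\mathbf n)$ be the space of $f\in A_d$ with $\|f\|_j\leq\mathbf n_j$ for all $j$. Then $\mathcal M=\bigoplus_{\mathbf n}A_m(\mathbf n)z^{\mathbf n}$ is a finitely generated multigraded module over $\kk[z_1,\dots,z_N]$. We claim that $z_1,\dots,z_N$ is a regular sequence on it.

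Let $f\in A_m(\mathbf n)$ satisfy $z_kfz^{\mathbf n}\in(z_1,\dots,z_{k-1})\mathcal M$. Writing $e_j$ for the unit vectors, this means that $f=\sum_{j<k}f_j$ with $f_j\in A_m(\mathbf n+e_k-e_j)$. Then
$$f=\varphi(f^p)=\sum_{j<k}\varphi(f^{p-1}f_j),\qquad f^{p-1}f_j\in A_{pm}(p\mathbf n+e_k-e_j).$$
By \eqref{split} and integrality, $\varphi(f^{p-1}f_j)\in A_m(\mathbf n-e_j)$. So $fz^{\mathbf n}$ lies in $(z_1,\dots,z_{k-1})\mathcal M$, as claimed.

Hence $\mathcal M$ is free, with a multihomogeneous basis. Setting $z_j=1$ gives a basis of $A_m$ such that each $A_m(\mathbf n)$ is spanned by a subset of it. In particular this holds for each step of each of the $N$ filtrations. The $j$-th filtration of $A_m$ is the complete flag defined by $\nu_j$, and the theorem follows.
\end{proof}

\subsection{Truncations}

From now on $H=\{x\in P\mid r(x)<h\}$, where $P$ is minuscule and $h\geq2$ is at most its Coxeter number. The case $H=P$ is allowed. We extend elements of $\PP^d(H)$ by zero to $P$, and $\tau_s$ denotes toggles in $H$ unless stated otherwise.

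A homogeneous ideal $\aaa\subset R$ is \emph{adapted} if
\begin{itemize}
\item[(A1)] for each order ideal $J\not\subseteq H$ of $P$, the space $\aaa\cap R_1$ contains an element of highest exponent $J$;
\item[(A2)] $\dim(R/\aaa)_d=\#\PP^d(H)$ for all $d$.
\end{itemize}

\begin{lem}\label{trunc}
Let $\aaa$ be adapted.

(i) The images of the $v_I$ with $I\subseteq H$ form a frame of $R/\aaa$. For $\lambda\in\PP^d(P)$, the image of $v_\lambda$ involves only exponents $\leq\lambda|_H$.

(ii) For $u\in U$, the ideal $u\aaa$ is adapted, and $u:R/\aaa\to R/u\aaa$ preserves highest terms.

(iii) There are scalars $c_y(\aaa)$, for $y\in P$ of rank $h$, with the following property. If $J$ is an order ideal with all ranks $\leq h$, the coefficient of $v_{J\cap H}$ in the image of $v_J$ is $\prod_{y\in J\setminus H}c_y(\aaa)$.
\end{lem}

\begin{proof}
If $\lambda$ is not supported on $H$, then (A1) and \eqref{straight} express $v_\lambda$ modulo $\aaa$ in terms of smaller exponents. By induction, it is a combination of $v_{\lambda'}$ with $\lambda'\in\PP^d(H)$ and $\lambda'<\lambda$. As $H$ comes first in the numbering, $\lambda'\leq\lambda|_H$. Together with (A2) this gives (i). Part (ii) follows from \eqref{act}.

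Let $c(J)$ be the coefficient in (iii). For two such ideals $J$ and $J'$, expand $v_Jv_{J'}-v_{J\cap J'}v_{J\cup J'}$ in $R$. Each exponent $\lambda$ that occurs is smaller than $J+J'$ and, for weight reasons, has the same sum over each colour.

Suppose that $\lambda$ agreed with $J+J'$ on $H$. Outside $H$ it would then involve only colours of the parity of $h$. So it would vanish in rank $h+1$, and hence above. Elements of rank $h$ have distinct colours, so $\lambda=J+J'$, a contradiction.

Thus $\lambda|_H<(J+J')|_H$, and (i) gives $c(J)c(J')=c(J\cap J')c(J\cup J')$. Moreover $c(J)=1$ for $J\subseteq H$. So (iii) holds with $c_y(\aaa)=c(\{x\mid x\leq y\})$.
\end{proof}

\subsection{Solution of the recurrence}

Let $g_s=u_sn_s$, where $u_s\in U$ depends only on the parity of $s$, and put $\kappa=g_2g_1$. Let $\aaa$ be a $\kappa$-stable homogeneous ideal, $A=R/\aaa$ and $\aaa_s=g_s\cdots g_1\aaa$. The ideal $\aaa_s$ depends only on the parity of $s$. The \emph{coefficients} $\F_t\in A_1$, $t\in\ZZ$, are the images of the $\kappa^tv_\emptyset$. We assume:
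\begin{itemize}
\item[(H)] $\kappa$ has finite order prime to $p$, the ideals $\aaa_0$ and $\aaa_1$ are adapted, and $\F_h$ is proportional to $\F_0$.
\end{itemize}
For $y$ of rank $h$, put $c_y=c_y(u_h^{-1}\aaa_h)$. Note that $u_h^{-1}\aaa_h=n_h\aaa_{h-1}$. For $\lambda\in\PP^m(H)$ put
$$C_s(\lambda)=\prod_{\substack{x\in H\\ r(x)\equiv s}}(-1)^{b_x(\lambda)}\prod_{\substack{y\in P\\ r(y)=h\equiv s}}c_y^{\,a_y(\lambda)},$$
with congruences modulo $2$.

\begin{thm}\label{solution}
Under (H), the $c_y$ are nonzero and $A_m$ has a basis $(\theta_\lambda)_{\lambda\in\PP^m(H)}$ with the following properties.

(i) For $s\geq0$, the highest term of $g_s\cdots g_1\theta_\lambda$ in $R/\aaa_s$ is
$$C_1(\lambda_0)\cdots C_s(\lambda_{s-1})\,v_{\lambda_s}.$$

(ii) There is a $\kappa$-stable filtration of $A_m$ by spans of basis vectors such that, on the associated graded, $\kappa\theta_\lambda=C_1(\lambda_0)C_2(\lambda_1)\,\theta_{\gamma\lambda}$.
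\end{thm}

\begin{proof}
\emph{Step 1: one half-step.} Let $I\subseteq H$ be an order ideal. Toggling it in $P$ gives $\tau_sI$ together with, when $s\equiv h$, the elements of rank $h$ that can be added to $I$. By \eqref{act} and Lemma \ref{trunc}, in $R/\aaa_s$ we get
$$g_sv_I=C_s(I)v_{\tau_sI}+\text{terms of smaller exponent}.$$
Since $g_s:R/\aaa_{s-1}\to R/\aaa_s$ is invertible and $\tau_s$ is a permutation, all $C_s(I)$ are nonzero. Taking $I=H$ shows that the $c_y$ are nonzero. By \eqref{add} and \eqref{straight},
\begin{equation}\label{half}
g_sv_\lambda\text{ has highest term }C_s(\lambda)v_{\tau_s\lambda}\text{ in }R/\aaa_s.
\end{equation}

Pull back the frame of $R/\aaa_s$ to $A$ by $g_s\cdots g_1$, and let $\nu_s$ be its highest exponent. These frames are periodic in $s$, with some even period $N$, and $\nu_s(\kappa f)=\nu_{s+2}(f)$.

\smallskip
\emph{Step 2: the product of the coefficients.} Put $\delta=\F_0\cdots\F_{h-1}$. By (H), the product of any $h$ consecutive $\F_t$ is a nonzero multiple of $\delta$. In particular $\delta$ is an eigenvector of $\kappa$. We show that $\nu_s(\delta)=\eta$; it suffices to treat $s=0,1$.

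Say that $f\in V$ has type $k$ if $f\in\pm v_{H_k}+\sum_{J\subsetneq H_k}\kk v_J$. Let $k+1<h$ and $s\equiv k+1$. The toggles of parity $s$ in $P$ permute the order ideals contained in $H_{k+1}$, and they send $H_k$ to $H_{k+1}$. By \eqref{act}, both $g_s$ and $g_s^{-1}$ send type $k$ to type $k+1$. Also $g_2$ fixes $v_\emptyset$.

So, as long as the types stay below $h$, the vectors
$$\kappa^tv_\emptyset,\qquad\kappa^{-t-1}v_\emptyset,\qquad g_1\kappa^tv_\emptyset,\qquad g_1\kappa^{-t-1}v_\emptyset\qquad(t\geq0)$$
have types $2t$, $2t+1$, $2t+1$, $2t$ respectively. For $s=0$ and for $s=1$, some $h$ consecutive $\F_t$ therefore have highest exponents $H_0,\dots,H_{h-1}$ in some order. Hence $\nu_s(\delta)=\eta$.

\smallskip
\emph{Step 3: proof of (i).} Theorem \ref{basis} gives a basis of $A_m$ on which all $\nu_s$ are injective. Label and scale it so that $\theta_\lambda$ has highest term $v_\lambda$ in frame $0$.

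By \eqref{half}, the monomials $v'_\lambda$ of frame $s-1$ form a second basis on which both $\nu_{s-1}$ and $\nu_s$ are injective. Every subspace $\{\nu_{s-1}\leq\lambda,\ \nu_s\leq\lambda'\}$ is spanned by the vectors it contains from either basis. Comparing dimensions, we see that $(\nu_{s-1},\nu_s)$ takes the same set of values on the two bases.

So if a vector $\theta$ of our basis has $\nu_{s-1}(\theta)=\lambda$, then $\nu_s(\theta)=\tau_s\lambda$. In the expansion of $\theta$ in the second basis, the term in $v'_\lambda$ thus provides the highest term for both frames. By \eqref{half}, the highest coefficient is multiplied by $C_s(\lambda)$ on passing from frame $s-1$ to frame $s$. Now (i) follows by induction on $s$.

\smallskip
\emph{Step 4: proof of (ii).} By (i), trajectories have period $N$. So $\Sigma(\lambda)=\lambda_0+\dots+\lambda_{N-1}$ is $\gamma$-invariant. We have $\nu_s(\kappa\theta_\lambda)=\lambda_{s+2}=(\gamma\lambda)_s$. If $\theta_{\lambda'}$ occurs in $\kappa\theta_\lambda$, then $\lambda'_s\leq(\gamma\lambda)_s$ for all $s$, because $\nu_s$ is injective on the basis. Hence either $\lambda'=\gamma\lambda$ or $\Sigma(\lambda')<\Sigma(\lambda)$. The coefficient of $\theta_{\gamma\lambda}$ is given by (i) with $s=2$. The filtration by the values of $\Sigma$ has the required property.
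\end{proof}

\subsection{The trace formula}

The signs are controlled by an identity of the kind used by Rush and Wang \cite{RW} to prove homomesy. Consider the following condition, which is empty when $H=P$:
\begin{itemize}
\item[(S)] for each $y\in P$ of rank $h$, the poset $H$ has exactly $\omega^{i(y)}$ elements of colour $i(y)$.
\end{itemize}

\begin{thm}\label{trace}
Assume (H) and (S). If $\lambda\in\PP^m(H)$ is fixed by $\gamma^k$, then
\begin{equation}\label{signs}
\sum_{s=1}^{2k}\ \sum_{\substack{x\in H\\ r(x)\equiv s}}b_x(\lambda_{s-1})=km(\omega,\omega).
\end{equation}
If moreover all $c_y$ equal $1$, then
$$\tr(\kappa^k\mid A_m)=\ee\bigl(\pm km(\omega,\omega)/2\bigr)\,\Fix(H,m,k),$$
for either choice of sign.
\end{thm}

\begin{proof}
Let $j(x)$ be the number of elements of colour $i(x)$ strictly below $x$. An order ideal $I$ has $j(x)$ elements of that colour if $x$ can be added to it, and $j(x)+1$ if $x$ can be removed. Expand one argument of $(\mu_I,\mu_I)=(\omega,\omega)$ in simple roots and use \eqref{pair}. Adding over a chain of $m$ ideals gives, for every $\lambda\in\PP^m(P)$,
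$$m(\omega,\omega)=\sum_{x\in P}b_x(\lambda)+\sum_{x\in P}\bigl(\omega^{i(x)}-j(x)\bigr)\bigl(a_x(\lambda)-b_x(\lambda)\bigr).$$
If $\lambda$ is supported on $H$, the terms with $x\notin H$ vanish, by (S) for those of rank $h$.

Sum this identity over the cyclic sequence $\lambda_0,\dots,\lambda_{2k-1}$. For each $x\in H$, the steps that toggle $x$ match these $2k$ states in pairs and exchange $a_x$ with $b_x$. So the second sum cancels, and the first gives
$$2km(\omega,\omega)=\sum_{s=1}^{2k}\ \sum_{\substack{x\in H\\ r(x)\equiv s}}\bigl(a_x(\lambda_{s-1})+b_x(\lambda_{s-1})\bigr).$$
The same sum with $a_x-b_x$ equals $|\lambda_{2k}|-|\lambda_0|=0$. This proves \eqref{signs}.

If all $c_y$ equal $1$, Theorem \ref{solution}(ii) computes the trace from a signed permutation matrix. The nonzero diagonal entries of its $k$-th power correspond to the fixed points of $\gamma^k$. If there is one, then $km(\omega,\omega)$ is an integer and all these entries equal $(-1)^{km(\omega,\omega)}$.
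\end{proof}

\section{Proof of cyclic sieving}\label{trois}

\subsection{Minuscule posets}

Take $H=P$, $\aaa=0$ and $u_s=1$. Then $\kappa=n_2n_1$ lifts a Coxeter element, so $\kappa^h\in T$ and (H) holds. The trajectory of $\emptyset$ runs up and down the ideals $H_j$ in $2h$ steps, removing each element once. So \eqref{signs} gives $(\omega,\omega)=|P|/h$.

The module $R_m$ is the reduction of a lattice, stable under the $\dot s_i$, in the simple complex module of highest weight $m\omega$. Let $\rho$ be the half-sum of the positive roots. By Kostant \cite{Ko}, over $\CC$ any lift of a Coxeter element is conjugate to $\exp(2\pi\sqrt{-1}\rho/h)$. There is no central ambiguity, because all lifts are conjugate under the torus. As $(\omega,\rho)=|P|/2$, we obtain
$$\tr(\kappa^k\mid R_m)=\ee(km|P|/2h)\,M(P,m;\ee(-k/h)).$$
By Theorem \ref{trace}, $\Fix(P,m,k)=M(P,m;\ee(-k/h))$. Complex conjugation gives Theorem \ref{main1}.\qed

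\subsection{The root poset of type $A_n$}

Take $G=SL(V_0)$, where $V_0$ has basis $\eps_1,\dots,\eps_{2n}$, and take $V=\bigwedge^nV_0$ and $h=n+1$. Then $P=[n]\times[n]$, the poset $H$ is dual to $\Phi^+(A_n)$, and $(\omega,\omega)=n/2$.

The $v_I$ are the wedges $\eps_K$ for $K=\{k_1<\dots<k_n\}$. Inclusion of order ideals is the entrywise order, and $I\subseteq H$ means that $k_j\leq2j$ for all $j$. The elements of rank $h$ have colours $2,4,\dots,2n-2$. The poset $H$ has $\min(j,n-j)=\omega^{2j}$ elements of colour $2j$, so (S) holds.

For a symplectic form $\beta$ on $V_0$, let $\aaa_\beta$ be the ideal of its Lagrangian Grassmannian. It contains $\Omega\wedge\bigwedge^{n-2}V_0$, where $\Omega$ is the bivector inverse to $\beta$. As $p$ is large, the sections of $\mathcal O(1)$ on this variety form a simple module, so they are restrictions of linear forms. By projective normality \cite{RR}, $(R/\aaa_\beta)_m$ has the Weyl character of $Sp_{2n}$ of highest weight $(m^n)$. Its dimension is $\#\PP^m(H)$ by \cite{P2}, so (A2) holds.

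Write $\eps_{[l]}=\eps_1\wedge\dots\wedge\eps_l$, and let $\Pf_\beta$ be the Pfaffian of $\beta$, a linear form on each $\bigwedge^{2j}V_0$.

\begin{lem}\label{pf}
If $\Pf_\beta(\eps_{[2j]})\neq0$ for all $j$, then $\aaa_\beta$ is adapted. For $y$ of rank $h$ and colour $2j$,
$$c_y(\aaa_\beta)=\Pf_\beta(\eps_{[2j-1]}\wedge\eps_{2j+1})/\Pf_\beta(\eps_{[2j]}).$$
\end{lem}

\begin{proof}
Suppose first that $\beta$ is block diagonal for the blocks $\{2j-1,2j\}$. Then $\Omega=\sum_j\Omega_j$, with $\Omega_j$ a nonzero multiple of $\eps_{2j-1}\wedge\eps_{2j}$.

Let $K$ satisfy $k_l>2l$ for some $l$. Among the last $n-l$ blocks, suppose that $a$ are contained in $K$ and $b$ are disjoint from $K$. Then $a>b$. Let $K_0$ be $K$ with these $a$ blocks removed, and let $\Omega'$ be the sum of the $\Omega_j$ over these $b$ blocks. As $(\Omega')^a=0$, the element $(\Omega-\Omega')^a\wedge\eps_{K_0}$ lies in $\aaa_\beta$. It is a nonzero multiple of $\eps_K$, plus terms in which some blocks of $K$ have moved to the left. These terms correspond to subideals with at least four fewer elements. So (A1) holds, and $c_y(\aaa_\beta)=0$.

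In general, symplectic Gram--Schmidt gives $\beta=u\beta^0$ with $u\in U$ and $\beta^0$ block diagonal. So $\aaa_\beta=u\aaa_{\beta^0}$ is adapted. Let $t$ be the coefficient of $\eps_{2j}$ in $u^{-1}\eps_{2j+1}$, and let $J=\{x\mid x\leq y\}$. Then $u^{-1}v_J=v_J+tv_{J\setminus y}+\cdots$, the other ideals being strictly contained in $J\setminus y$. Hence $c_y(\aaa_\beta)=t$. The ratio of Pfaffians is also $t$, because $\Pf_{\beta^0}(\eps_{[2j-1]}\wedge\eps_{2j+1})=0$.
\end{proof}

Put $g^{(i)}=x_i(t_i)\dot s_i$ and $\kappa_0=g^{(1)}\cdots g^{(2n-1)}$. Then $\kappa_0\eps_l=\eps_{l+1}+(-1)^{l-1}t_l\eps_1$ for $l<2n$, and $\kappa_0\eps_{2n}=-\eps_1$. This is a companion matrix. Choose the $t_i$ so that its characteristic polynomial is $1+X^2+\dots+X^{2n}$.

The vectors $f_l=\kappa_0^{l-1}\eps_1$ are then indexed by $\ZZ/(2n+2)$. Their linear relations are spanned by $\sum f_{2l}=0$ and $\sum f_{2l+1}=0$, and $f_1\wedge\dots\wedge f_l=\eps_{[l]}$. So there is a $\kappa_0$-invariant alternating form $\beta$ with $\beta(f_l,f_{l+1})=1$, for which nonconsecutive $f_l$ are orthogonal. It satisfies
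\begin{equation}\label{two}
\Pf_\beta(\eps_{[2j]})=1\quad(1\leq j\leq n),\qquad\kappa_0^{n+1}\eps_{[n]}\in\kk\eps_{[n]}+\aaa_\beta.
\end{equation}
The first property is clear, and shows that $\beta$ is symplectic. For the second, note that $f_{n+2},\dots,f_{2n+1}$ span the orthogonal of $Z=\langle f_1,\dots,f_n\rangle$. A Lagrangian subspace meets $Z$ nontrivially if and only if it meets $Z^\perp$ nontrivially. So the two linear forms have the same zero set on the Lagrangian Grassmannian. They are proportional there, because $\mathcal O(1)$ generates the Picard group.

We now reorder the factors of $\kappa_0$. Cut the product as $\kappa_0=g'g$. Then $gg'$ preserves $\beta'=g\beta=(g')^{-1}\beta$, and both $g$ and $(g')^{-1}$ carry the pair $(\kappa_0,\beta)$ to $(gg',\beta')$. As $g^{(i)}$ fixes $\eps_{[l]}$ for $i\neq l$, one of these two elements fixes any given $\eps_{[l]}$. So \eqref{two} passes to $(gg',\beta')$.

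Such rotations, together with commutations of nonadjacent factors, connect any two orderings of the nodes of a path. We thus reach $\kappa=g_2g_1$, where $g_s\in Un_s$ collects the factors whose node has the parity of $s$ in the sense of Section \ref{un}. Let $\beta_0$ be the resulting invariant form, and $\beta_s=g_s\cdots g_1\beta_0$. One more rotation shows that $\Pf_{\beta_s}(\eps_{[2j]})=1$ for all $s$. By Lemma \ref{pf}, (H) holds for $\aaa=\aaa_{\beta_0}$.

Apply Lemma \ref{pf} to the form $n_h\beta_{h-1}=u_h^{-1}\beta_h$. Since $n_h\eps_{[2j]}=\eps_{[2j-1]}\wedge\eps_{2j+1}$ and $u_h\eps_{[2j]}=\eps_{[2j]}$, we get
$$c_y=\Pf_{\beta_{h-1}}(\eps_{[2j]})/\Pf_{\beta_h}(\eps_{[2j]})=1.$$

Finally, $\kappa^k\in Sp_{2n}$ has eigenvalues $q^{\pm1},\dots,q^{\pm n}$, with $q=\ee(k/2h)$. Weyl's character and denominator formulas give
$$\tr(\kappa^k\mid A_m)=q^{-mn(n+1)/2}\prod_{1\leq i\leq j\leq n}\frac{1-q^{2m+i+j}}{1-q^{i+j}},$$
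where the product is read as a polynomial in $q$. The first factor is $\ee(-km(\omega,\omega)/2)$. Theorem \ref{trace} and Remark \ref{cat} prove Theorem \ref{main2} in type $A_n$.

\subsection{The root poset of type $H_3$}

Take $G$ of type $E_7$, with nodes $1,3,4,5,6,7$ along a path and node $2$ attached to $4$. Here
\begin{equation}\label{e7}
2\omega=2\alpha_1+3\alpha_2+4\alpha_3+6\alpha_4+5\alpha_5+4\alpha_6+3\alpha_7,\qquad(\omega,\omega)=3/2.
\end{equation}
The first ten ranks of $P$ carry the following colours:
$$\begin{array}{c|cccccccccc}
\text{rank}&1&2&3&4&5&6&7&8&9&10\\\hline
\text{colours}&7&6&5&4&2,3&1,4&3,5&4,6&2,5,7&4,6
\end{array}$$
Write $i_k$ for the element of colour $i$ and rank $k$. Covers join elements of consecutive ranks and adjacent colours. Take $h=10$. Then $H$ is dual to $\Phi^+(H_3)$, and $\#\PP^d(H)=\#\PP^d(P')$ for all $d$ \cite{HPPW}. Condition (S) is read off from the table.

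\smallskip
\emph{The automorphism.} The highest root $\vartheta$ is orthogonal to the subsystem $D_6$ on the nodes $2,\dots,7$. Let $2\rho'$ be the sum of the positive roots of $D_6$. It pairs oddly with the half-spin weights and evenly with the vector weights of $D_6$.

We have $V=V^-\oplus V^+$. Here $V^-$ is spanned by the $32$ weights orthogonal to $\vartheta$ and is a half-spin module, while $V^+$ is spanned by the other $24$ and is a sum of two vector modules. Let $\aaa'\supset V^+$ be the ideal of the spinor variety in $\mathbb P((V^-)^*)$. Then $R/\aaa'$ is the coordinate ring attached to $P'$, so $\aaa'$ and all its translates satisfy (A2).

Let $\kappa'\in T$ be the value of the cocharacter $2\rho'+2\vartheta$ at $\xi=\ee(1/20)$. The positive roots of $D_6$ take the values $\xi^{2l}$, $1\leq l\leq9$, at $\kappa'$. The root $\vartheta$ takes the value $\xi^4$. The other positive roots restrict to half-spin weights, so their values are odd powers of $\xi$. Hence $\kappa'$ is regular. Also $(\kappa')^{10}=\pm1$ on $V^\pm$, and
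\begin{equation}\label{trh}
\tr\bigl((\kappa')^k\mid(R/\aaa')_m\bigr)=\xi^{15km}M(P',m;\xi^{-2k}).
\end{equation}

By Steinberg \cite[Theorem 1.4]{St}, for any fixed ordering of the nodes, every regular element is conjugate to a product $\prod_ix_i(t_i)\dot s_i$. So $(\kappa',\aaa')$ is conjugate to a pair $(\kappa,\aaa)$ with $\kappa=g_2g_1$ and $g_s\in Un_s$. We have $\kappa^{20}=1$, and $\kappa^{10}=-1$ on $A_1$. To establish (H), it remains to prove (A1).

\smallskip
\emph{Proof of (A1).} The element $\sigma=\kappa^{10}$ is an involution, and $(\sigma+1)V$ is a subspace of $\aaa$ of dimension $24$. The ninth power of a bipartite Coxeter word is a reduced word for the longest element $w_0=-1$. So $\kappa^9\in Bw_0B$, and $\sigma\in BwB$ with $w=w_0w'$, where $w'$ is a product of distinct simple reflections. As $\sigma^2=1$, we have $w^2=(w')^2=1$. Hence these simple reflections commute pairwise.

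Write $\sigma=u\dot wb$ with $u\in U$, $b\in B$, and let $w$ act on order ideals through their weights. If $wJ\neq J$, then \eqref{act} shows that
\begin{equation}\label{maxj}
(\sigma+1)b^{-1}v_J\text{ has highest exponent }\max(J,wJ).
\end{equation}
So $w$ has at most $24$ cycles of length two on the $56$ weights, and it fixes some weight $\mu$. Then $2\mu=\mu-w'\mu$ is a combination of the simple roots occurring in $w'$. By \eqref{e7}, the coefficients of $\alpha_2,\alpha_5,\alpha_7$ in $2\mu$ are odd. So the nodes $2,5,7$ occur in $w'$, and their neighbours $4,6$ do not.

Now let $J\not\subseteq H$. Then $J$ contains $4_{10}$ or $6_{10}$, and hence every element of rank at most $8$. It has at least $4$ elements of colour $4$ or at least $3$ of colour $6$, and so does $w'J$. By \eqref{e7} and $w_0=-1$, the ideal $wJ$ has at most $2$ elements of colour $4$ or at most $1$ of colour $6$. So it misses $4_8$ or $6_8$, and $wJ<J$. Now \eqref{maxj} gives (A1) for $\aaa$. The same argument, applied to $g_1g_2$, gives (A1) for $g_1\aaa$.

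\smallskip
\emph{The constants.} Apply Theorem \ref{solution}(i) with $m=1$ and $s=20$. Since $\kappa^{10}=-1$ on $A_1$, every trajectory closes after $20$ steps, and the product of the $C_s$ along it is $-1$. By \eqref{signs}, the signs contribute $(-1)^{15}$. So the factors $c_y$ met along any trajectory have product $1$.

Describe order ideals by their maximal elements. Applying $\tau_1$ and $\tau_2$ alternately gives
\begin{gather*}
\{2_9,5_9\},\ \{4_8,7_9\},\ \{3_7,7_9\},\ \{1_6,6_8\},\ \{5_7\},\\
\{4_6\},\ \{1_6,2_5\},\ \{1_6\},\ \{3_5\},\ \{2_5\}.
\end{gather*}
Both ends are fixed by $\tau_2$. So in $20$ steps, $\tau_2$ is applied once to each of these ideals. The element $4_{10}$ can be added only to the first of them, and $6_{10}$ to none. Hence $c_{4_{10}}=1$. In the same way the trajectory through $H_0,\dots,H_9$ gives $c_{4_{10}}c_{6_{10}}=1$.

So both constants equal $1$. As $\xi^{15km}=\ee(km(\omega,\omega)/2)$, Theorem \ref{trace} and \eqref{trh} give $\Fix(H,m,k)=M(P',m;\ee(-k/10))$. Complex conjugation and Remark \ref{cat} prove Theorem \ref{main2} in type $H_3$.

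\subsection{The remaining root posets}

Johnson and Liu \cite{JL} construct a bijection between $\PP^m(\Phi^+(B_n))$ and $\PP^m([n]\times[n])$ which commutes with rowmotion. So type $B_n$ follows from Theorem \ref{main1} and Remark \ref{cat}.

The dual of $\Phi^+(I_2(h))$, $h\geq3$, is a chain $y_1<\dots<y_{h-2}$ with two incomparable elements $y',y''$ on top. Encode $\lambda$ by $D=\lambda(y')-\lambda(y'')\in\ZZ$ and by the $h$ nonnegative gaps
\begin{gather*}
m-\lambda(y_1),\quad\lambda(y_1)-\lambda(y_2),\quad\dots,\\
\lambda(y_{h-2})-\max(\lambda(y'),\lambda(y'')),\quad\min(\lambda(y'),\lambda(y'')),
\end{gather*}
whose sum is $m-|D|$. Toggling rank $j$ exchanges gaps $j$ and $j+1$, and toggling the top rank also negates $D$. So rowmotion rotates the gaps and negates $D$. With $d=h/\gcd(h,k)$, this gives
$$\sum_m\Fix(\Phi^+(I_2(h)),m,k)\,t^m=\frac{1+(-1)^kt}{(1-t)(1-t^d)^{h/d}}.$$
By the $q$-binomial theorem,
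$$\sum_m\Cat(I_2(h),m;q)\,t^m=\frac{1+q^ht}{\prod_{j=0}^h(1-q^{2j}t)}.$$
The two series agree at $q=\ee(k/2h)$. This completes the proof of Theorem \ref{main2}.\qed

\begin{ex}
We return to type $A_2$ from Example \ref{exa}, using the pair $(\kappa_0,\beta)$. Write $f_{ij}=f_i\wedge f_j$. The ideal $\aaa_\beta$ is generated by $f_{12}+f_{34}+f_{14}$. Up to sign the coefficients are
$$Z_0=f_{12},\qquad Z_1=-f_{23},\qquad Z_2=f_{34}.$$
With $X=f_{13}$ and $Y=-f_{24}$, the Pl\"ucker relation becomes
$$XY+Z_0Z_1+Z_1Z_2+Z_2Z_0=0.$$
The operator $-\kappa_0$ on $A_1$ permutes $Z_0,Z_1,Z_2$ cyclically and exchanges $X$ and $Y$. These are the orbits of sizes $3$ and $2$. In every degree $m$, the monomials not divisible by $XY$ form a basis permuted by $(-1)^m\kappa_0$, in agreement with Theorem \ref{trace}.
\end{ex}

\end{document}
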